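\documentclass[letterpaper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark*}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ram}{\operatorname{Ram}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\begin{abstract}
Ross and Witt Nystr\"om found boundary data on $\PP^1$ for which the harmonic discs of the solution to the complex Homogeneous Monge-Amp\`ere equation miss an open set. We show that every compact K\"ahler manifold carries smooth boundary data with no harmonic disc at all. Such data form a $C^0$-open set, which is dense in $W^{2,p}$ for every finite $p$. For integral K\"ahler classes we then prove that leaves do exist locally: almost every point, for the Monge-Amp\`ere measure of its fibre, lies on a small holomorphic graph along which the solution is harmonic.
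\end{abstract}

\title[Global and Local Harmonic Discs of the HMAE]{Global and Local Harmonic Discs for the Complex Homogeneous Monge-Amp\`ere Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Fix a compact connected K\"ahler manifold $(X,\omega)$, with $n=\dim X\ge1$ and $V=\int_X\omega^n$, and write $\omega_u=\omega+dd^cu$. Denote the unit disc by $\D$, and by $\mathcal B$ the set of smooth functions $\phi$ on $X\times\partial\D$ such that each $\phi_\tau:=\phi(\cdot,\tau)$ satisfies $\omega_{\phi_\tau}>0$. Every $\phi\in\mathcal B$ has a unique continuous extension $\Phi$ to $X\times\overline\D$ that solves the complex Homogeneous Monge-Amp\`ere equation (HMAE)
$$\omega+dd^c\Phi\ge0,\qquad(\omega+dd^c\Phi)^{n+1}=0.$$
Building on work of Chen \cite{Chen} and B\l ocki \cite{Blocki}, Chu, Tosatti and Weinkove \cite{CTW} proved that $\Phi\in C^{1,1}(X\times\overline\D)$.

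\begin{definition*}
A \emph{harmonic graph} of $\Phi$ over a domain $D\subset\D$ is a holomorphic map $g\colon D\to X$ such that
$$g^*\omega+dd^c\big[\Phi(g(\tau),\tau)\big]=0\quad\text{on }D.$$
A \emph{harmonic disc} is a harmonic graph over the whole of $\D$.
\end{definition*}

When $\Phi$ is smooth and fibrewise K\"ahler, its harmonic discs foliate $X\times\D$. The partial regularity theory of Chen and Tian \cite{ChenTian} predicted that much of this foliation survives in general. Ross and Witt Nystr\"om \cite{RWN} disproved this by finding data on $\PP^1$ whose harmonic discs miss a nonempty open set, and continue to do so after $C^2$-small perturbations. Their examples still have infinitely many harmonic discs. Our first result removes all the discs, on any manifold, by a small perturbation of any given data.

\begin{mainthm}\label{thm:A}
Let $(X,\omega)$ be any compact K\"ahler manifold. The set of $\phi\in\mathcal B$ whose solution has no harmonic disc is open in $\mathcal B$ for the $C^0$ topology. It is dense in $\mathcal B$ for the $W^{2,p}$ topology for every $p<\infty$, and hence for the $C^{1,\alpha}$ topology for every $\alpha<1$.

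The same holds for harmonic graphs over any fixed domain $D\subset\D$ that contains the intersection of $\D$ with a neighbourhood of some point of $\partial\D$.
\end{mainthm}

\begin{remark*}
One cannot take $p=\infty$. By Donaldson's openness theorem \cite[Theorem 1]{Donaldson}, data that are $C^2$-close to zero give a foliation by harmonic discs.
\end{remark*}

The discs in Theorem \ref{thm:A} are destroyed by branching. We glue into the boundary data small copies of a periodic solution, made from the Weierstrass function, none of whose leaves is single valued.

One may then ask whether branching can accumulate so much that no leaves remain even locally. Our second result says that it cannot. Put
$$\Ent(u)=\int_X\log\Big(\frac{\omega_u^n}{\omega^n}\Big)\omega_u^n,\qquad I(\phi)=\sup|\phi|+\sup_{\tau\in\partial\D}\Ent(\phi_\tau),$$
and let $\D(\tau_0,r)=\{\tau:|\tau-\tau_0|<r|1-\bar\tau_0\tau|\}$.

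\begin{mainthm}\label{thm:B}
Suppose that $[\omega]$ is a real multiple of an integral class, which is automatic if $n=1$. There is a constant $C=C(X,\omega)$ such that for all $\phi\in\mathcal B$, $\tau_0\in\D$ and $0<r<1$, the set
$$K=\{g(\tau_0): g\text{ is a harmonic graph of $\Phi$ over }\D(\tau_0,r)\}$$
is compact and satisfies
$$\int_{X\setminus K}\omega_{\Phi_{\tau_0}}^n\le\frac{C\,I(\phi)}{\log(1/r)}.$$
In particular, for every $\tau_0\in\D$ and $\omega_{\Phi_{\tau_0}}^n$-almost every $x$, the point $(x,\tau_0)$ lies on a harmonic graph.
\end{mainthm}

Thus harmonic graphs exist over every $\D(\tau_0,r)$ with $r<e^{-CI(\phi)/V}$. Proposition \ref{prop:sphere} shows that this exponential dependence cannot be improved. In Section \ref{sec:last} we extend the theorem to weak geodesics between K\"ahler potentials, and show that $\omega+dd^c\Phi$ is laminar when $n=1$.

To prove Theorem \ref{thm:B} we approximate $(\omega+dd^c\Phi)^n$ by random curves with about $k^n$ sheets over $\D$. Such curves would normally have about $k^{n+1}$ branch points. The HMAE cancels this leading term, and the K-energy bounds the next one. The argument needs a line bundle, and we do not know whether the theorem holds for all K\"ahler classes.

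\subsection*{Comparison with other works}

Theorem \ref{thm:A} strengthens Theorems 2 and 3 of \cite{RWN}. The idea of proving stability by passing to a limit of harmonic discs is taken from that paper, but we make no use of the Hele-Shaw flow. Further examples obtained from the flow are in \cite{RWNrank} and the survey \cite{RWNsurvey}. Xiao and Yao \cite{XY} and Guo and Sheng \cite{GS} have recently constructed weak geodesics that degenerate in the fibre directions, the latter by means of branched covers. These results concern the rank of the solution on part of the product. In the positive direction, Yao \cite{Yao} obtains a foliation by discs where the data are locally small. We know of no earlier example of data in $\mathcal B$ with no harmonic disc. The use of a square root to exclude holomorphic graphs goes back to Wermer \cite{Wermer}.

Local leaves exist for $C^3$ solutions of constant rank by Bedford and Kalka \cite{BK}. In two variables Yang and You \cite{YY} have lowered this to $C^2$. On the other hand, Dujardin \cite{Dujardin} constructed non-laminar solutions that are $C^{1,\alpha}$ for all $\alpha<1$. Dujardin and Guedj \cite{DG} suggest that the critical regularity is $C^{1,1}$, and to our knowledge that case was open. Theorem \ref{thm:B} and Corollary \ref{cor:geodesic} treat it for compact polarized fibres. They do not settle the purely local question.

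Several ingredients in the proof of Theorem \ref{thm:B} are borrowed. The Bergman approximation is a disc version of that of Phong and Sturm \cite{PS}. Our energy estimate combines the convexity of the Chow norm, due to Zhang \cite{Zhang}, with Donaldson's quantization of the K-energy \cite{Donaldson2}. Our formula for the expected number of branch points is a probabilistic form of Paul's relation between the K-energy and the hyperdiscriminant \cite{Paul}. Extracting graphs from a Riemann-Hurwitz count is a method of Bedford, Lyubich and Smillie \cite{BLS}, developed by de Th\'elin \cite{deThelin}.

\section{Harmonic Graphs}

\subsection{Conventions}

We take $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and identify forms on a factor of a product with their pullbacks. Euclidean discs in $\C$ are denoted by $B(a,r)$.

By a \emph{solution} we mean a continuous function on $X\times\overline\D$ that satisfies the HMAE, whatever its boundary values. The comparison principle says that a continuous $\omega$-plurisubharmonic ($\omega$-psh) function that lies below a solution on $X\times\partial\D$ lies below it everywhere. The same is true on bounded domains of $\C^{n+1}$; see \cite{BT,Blocki}. Hence any two solutions satisfy
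\begin{equation}\label{eq:stability}
\sup_{X\times\overline\D}|\Phi-\Phi'|=\sup_{X\times\partial\D}|\Phi-\Phi'|.
\end{equation}

Give $\Hol(D,X)$ the topology of locally uniform convergence. For $g\in\Hol(D,X)$, the current $g^*\omega+dd^c[\Phi(g(\tau),\tau)]$ is a positive measure on $D$. We call its total mass the \emph{defect} $\df_\Phi(g)\in[0,\infty]$. The harmonic graphs are the maps of defect zero.

\subsection{Compactness}

\begin{lemma}\label{lem:area}
There are $\hbar,C>0$, depending only on $(X,\omega)$, such that the following hold for every holomorphic map $g$ from a neighbourhood of $\overline{B(a,r)}$ to $X$.
\begin{enumerate}
\item If $\int_{B(a,r)}g^*\omega\le\hbar$, then $r^2|g'(a)|^2\le C\int_{B(a,r)}g^*\omega$.
\item If $v$ is continuous near $\overline{B(a,r)}$ and $\beta:=g^*\omega+dd^cv\ge0$, then for $0<\theta<1$
$$\int_{B(a,\theta r)}g^*\omega\le\beta(B(a,r))+\frac{\osc_{B(a,r)}v}{\log\theta^{-2}}.$$
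\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) is the mean value inequality \cite[Lemma 4.3.1]{MS}. For (2), integrate $g^*\omega=\beta-dd^cv$ against
$$\chi(\tau)=\min\Big\{1,\frac{\log^+(r/|\tau-a|)}{\log(1/\theta)}\Big\}.$$
By Jensen's formula, $\log\theta^{-2}\int\chi\,dd^cv$ is the difference between the averages of $v$ over the circles of radii $r$ and $\theta r$.
\end{proof}

\begin{proposition}\label{prop:compact}
Let solutions $\Phi^l$ converge uniformly to a solution $\Phi$, and let $D\subset\D$ be a domain. The set of $g\in\Hol(D,X)$ with $\df_{\Phi^l}(g)\le\hbar/2$ for some $l$ is relatively compact. Moreover, if $g_l\to g$ in $\Hol(D,X)$ then
$$\df_\Phi(g)\le\liminf_l\df_{\Phi^l}(g_l).$$
\end{proposition}

\begin{proof}
Choose $\theta$ so that $\osc\Phi^l\le\frac\hbar2\log\theta^{-2}$ for all $l$. Suppose that $\df_{\Phi^l}(g)\le\hbar/2$ and $\overline{B(a,r)}\subset D$. Lemma \ref{lem:area}(2) gives $\int_{B(a,\theta r)}g^*\omega\le\hbar$, and then Lemma \ref{lem:area}(1) gives $|g'(a)|\le C/(\theta r)$. The first claim follows from the Arzel\`a-Ascoli theorem.

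If $g_l\to g$, then $\Phi^l(g_l(\tau),\tau)\to\Phi(g(\tau),\tau)$ and $g_l^*\omega\to g^*\omega$ locally uniformly. So the measures that define the defects converge weakly, which gives the second claim.
\end{proof}

\begin{corollary}\label{cor:open}
The harmonic graphs of a solution $\Phi$ over $D$ form a compact set $\mathcal H_\Phi(D)$. If it is empty, then so is $\mathcal H_{\Phi'}(D)$ for every solution $\Phi'$ whose boundary values are sufficiently $C^0$-close to those of $\Phi$.
\end{corollary}

\begin{proof}
Combine Proposition \ref{prop:compact} with \eqref{eq:stability}.
\end{proof}

\section{Branched Models}

\subsection{An Example on the Sphere}

For $t\in\C$ let
$$M(t)=\begin{pmatrix}1+t^2&-t\\-t&1\end{pmatrix}\in SL_2(\C),$$
acting on $\PP^1$ by M\"obius transformations.

\begin{lemma}\label{lem:simple}
If $h\colon B(0,3)\to\PP^1$ is holomorphic and $M(t)\cdot h(t)$ is constant, then $h$ has a simple zero or a simple pole.
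\end{lemma}

\begin{proof}
Call the constant $[w_0:w_1]$. Inverting $M(t)$ gives
$$h(t)=\frac{w_0+tw_1}{tw_0+(1+t^2)w_1},$$
where the numerator and denominator have no common zero. If $|w_0|<3|w_1|$, the numerator has a simple zero in $B(0,3)$. Otherwise $|(1+t^2)w_1|<|tw_0|$ for $|t|=1$. By Rouch\'e's theorem the denominator then has exactly one zero in the unit disc, counted with multiplicity.
\end{proof}

This already gives examples on $\PP^1$. The case $r=1$ below produces data with no harmonic disc, and small $r$ shows the sharpness of Theorem \ref{thm:B}.

\begin{proposition}\label{prop:sphere}
Let $(X,\omega)=(\PP^1,\omega_{FS})$ and $0<r\le1$. With $t=3\tau/r$, put
$$\Psi(z,\tau)=\tfrac12\log\big(|(1+t^2)z^2-t|^2+|1-tz^2|^2\big)-\log(1+|z|^2).$$
For all small $\delta>0$, the solution with boundary data $\phi=(1-\delta)\Psi|_{\PP^1\times\partial\D}\in\mathcal B$ has no harmonic graph over $\D(0,r)$. Moreover $I(\phi)\le C\log(3/r)$ for an absolute constant $C$.
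\end{proposition}

\begin{proof}
The function $\Psi$ is smooth on $\PP^1\times\overline\D$, and $\omega_{FS}+dd^c\Psi=\frac12F^*\omega_{FS}$ for the holomorphic map $F(z,\tau)=M(t)\cdot z^2$. Thus $\Psi$ is a solution, $\phi\in\mathcal B$, and $F$ is constant along any harmonic graph $g$ of $\Psi$. Since $g^2$ has no simple zeros or poles, Lemma \ref{lem:simple} shows that $\mathcal H_\Psi(\D(0,r))$ is empty. Now apply Corollary \ref{cor:open}.

Finally $\|M(t)^{\pm1}\|\le Cr^{-2}$. Hence $|\phi|\le C\log(3/r)$ and $\omega_{\phi_\tau}\le Cr^{-8}\omega_{FS}$, which bounds $I(\phi)$.
\end{proof}

\subsection{A Periodic Model}

Let $\HH$ be the upper half plane and $\Delta=B(5i,4)\Subset\HH$.

\begin{proposition}\label{prop:model}
There is a smooth real function $Q(\xi,\sigma)$ on $\C\times\overline\HH$, which is $\mathbb Z[i]$-periodic in $\xi$ and bounded together with each of its derivatives, with the following property. For every $b\in\C$ the function
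$$U_b(\zeta,\sigma)=|\zeta|^2+Q(\zeta_1+b,\sigma)$$
is psh on $\C^n\times\HH$ and satisfies $(dd^cU_b)^{n+1}=0$, and there is no holomorphic $\gamma\colon\Delta\to\C^n$ for which $U_b(\gamma(\sigma),\sigma)$ is harmonic.
\end{proposition}

\begin{proof}
Let $\wp$ be the Weierstrass function of the lattice $\mathbb Z[i]$. Since $\wp(i\xi)=-\wp(\xi)$, it vanishes at its critical point $(1+i)/2$. As $\wp$ has degree two, all its zeros and poles are therefore double.

The forms $dd^c|\xi|^2$ and $\frac1{2\pi}\wp^*\omega_{FS}$ both have mass $1/\pi$ on $\C/\mathbb Z[i]$. So there is a smooth periodic $Q_0$ with $dd^c(|\xi|^2+Q_0)=\frac1{2\pi}\wp^*\omega_{FS}$. The function $t(\sigma)=6(\sigma-3i)/(\sigma+3i)$ and its derivatives are bounded on $\overline\HH$, and it maps $\Delta$ biholomorphically onto $B(0,3)$. Set
$$Q(\xi,\sigma)=Q_0(\xi)+\frac1{2\pi}\log\frac{\|M(t(\sigma))(\wp(\xi),1)^T\|^2}{1+|\wp(\xi)|^2}.$$
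This extends smoothly across the poles of $\wp$ and has the stated bounds. With $F(\zeta,\sigma)=M(t(\sigma))\cdot\wp(\zeta_1+b)$ we have
$$dd^cU_b=\frac1{2\pi}F^*\omega_{FS}+dd^c\big(|\zeta_2|^2+\dots+|\zeta_n|^2\big),$$
which is semipositive of rank at most $n$. If it vanished along the graph of $\gamma$, then $F$ would be constant on that graph. This contradicts Lemma \ref{lem:simple}, because $\wp(\gamma_1+b)$ has no simple zeros or poles.
\end{proof}

The next lemma lets us recognise $U_b$ from its boundary values. Write
$$\Pi_r=\{(\zeta,\sigma)\in\C^n\times\overline\HH:|\zeta|\le r,\ |\sigma|\le r\}.$$

\begin{lemma}\label{lem:blowup}
Let $A>0$, and let $u_l$ be functions such that for each $r$ the following hold for all large $l$: $u_l$ is continuous on $\Pi_r$, it is psh with $(dd^cu_l)^{n+1}=0$ in the interior, and $|u_l-|\zeta|^2|\le A$ on $\Pi_r$. If $u_l\to U_b$ locally uniformly on $\C^n\times\mathbb R$, then $u_l\to U_b$ locally uniformly on $\C^n\times\HH$.
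\end{lemma}

\begin{proof}
We may assume that $|Q|\le A$. Fix $r$ with $\theta:=2A/r^2<1$, and let $\delta_l$ be the supremum of $|u_l-U_b|$ over the part of $\Pi_r$ where $\sigma$ is real. The harmonic function
$$h_r(\sigma)=2A\operatorname{Re}(\sigma^2/r^2-2i\sigma/r)$$
satisfies $h_r\ge2A|\sigma|^2/r^2$ on $\Pi_r$. Let $(u,v)$ be either $(u_l,U_b)$ or $(U_b,u_l)$. We claim that
$$(1-\theta)u\le v+h_r+\theta A+\delta_l\quad\text{on }\partial\Pi_r.$$
Where $|\zeta|=r$ we have $(1-\theta)u\le r^2-A\le v$. On the rest of the boundary we use $(1-\theta)u\le u+\theta A$, together with $u\le v+2A$ where $|\sigma|=r$ and $u\le v+\delta_l$ where $\sigma$ is real. This proves the claim.

By the comparison principle the inequality holds throughout $\Pi_r$, and so
$$|u_l-U_b|\le\theta(|\zeta|^2+2A)+h_r(\sigma)+\delta_l\quad\text{on }\Pi_r.$$
Let $l\to\infty$ and then $r\to\infty$.
\end{proof}

\section{Random Curves and the HMAE}\label{sec:random}

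In this section $\omega$ is the curvature form of a Hermitian line bundle $L$. We fix $\phi\in\mathcal B$ with solution $\Phi$, and put $T=\omega+dd^c\Phi$ and $I=I(\phi)$. The integer $k$ is large enough for $L^k$ to be very ample. Constants $C$ depend only on $(X,\omega,L)$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $k\to\infty$; they may depend on $\phi$ but are uniform in $\tau$.

\subsection{Energy Functionals}

Give $K_X$ the metric $|dz_1\wedge\dots\wedge dz_n|^2=(dd^c|z|^2)^n/\omega^n$, whose curvature is $\kappa=-\Ric\omega$. For $\omega$-psh $u\in C^{1,1}(X)$ let
$$E(u)=\sum_{j=0}^n\int_Xu\,\omega_u^j\wedge\omega^{n-j},\qquad E_\kappa(u)=\sum_{j=0}^{n-1}\int_Xu\,\kappa\wedge\omega_u^j\wedge\omega^{n-1-j}.$$
Both are bounded in absolute value by $C\sup|u|$. Integration by parts gives
\begin{equation}\label{eq:cocycle}
E(u)-E(v)=\sum_{j=0}^n\int_X(u-v)\,\omega_u^j\wedge\omega_v^{n-j}.
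\end{equation}
For $\omega$-psh $\Psi\in C^{1,1}(X\times\D)$ and $\chi\in C_c^\infty(\D)$ it also gives
\begin{equation}\label{eq:push}
\begin{split}
\int\chi\,(\omega+dd^c\Psi)^{n+1}&=\int_\D E(\Psi_\tau)\,dd^c\chi,\\
\int\chi\,\kappa\wedge(\omega+dd^c\Psi)^n&=\int_\D E_\kappa(\Psi_\tau)\,dd^c\chi.
\end{split}
\end{equation}
In particular $E(\Psi_\tau)$ is subharmonic, while $E(\Phi_\tau)$ is harmonic on $\D$ and continuous on $\overline\D$.

For a K\"ahler potential $u$ let $S_u=\tr_{\omega_u}\Ric\omega_u$, with average $\bar S$. The K-energy
$$\mathcal M=\Ent+E_\kappa+\frac{\bar S}{n+1}E$$
has differential $\dot u\mapsto-\int_X\dot u\,(S_u-\bar S)\,\omega_u^n$; see \cite{ChenK}. Note that $\Ent\ge0$ by Jensen's inequality, and that $\mathcal M(\phi_\tau)\le CI$.

\subsection{Bergman Approximation}

Let $N=\dim H^0(X,L^k)$. A K\"ahler potential $u$ defines the norm
$$\|s\|_u^2=\frac NV\int_X|s|^2e^{-ku}\omega_u^n$$
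on $H^0(X,L^k)$. It also defines the function $\rho_u=e^{-ku}\sum_j|s_j|^2$, where $(s_j)$ is any orthonormal basis for this norm. We use the Bergman kernel expansion \cite{Zelditch,Lu}, \cite[Section 4.1]{MM}, which in this normalization reads
\begin{equation}\label{eq:TYZ}
\rho_u=1+\frac{S_u-\bar S}{2k}+O(k^{-2})\quad\text{in }C^2(X),
\end{equation}
uniformly for $u$ in a $C^\infty$-compact set of K\"ahler potentials.

Write $\|s\|_u^2=\langle G_us,s\rangle_0$. A smooth loop in $GL_N(\C)$ is the product of a unitary loop and a loop that extends to a smooth map $\overline\D\to GL_N(\C)$, holomorphic on $\D$ \cite[Theorem 8.1.1]{PrS}. Applying this to $G_{\phi_\tau}^{1/2}$ yields such a map $A$ with
$$G_{\phi_\tau}=A(\tau)^*A(\tau)\quad\text{for }\tau\in\partial\D.$$
Let $s_1(\tau),\dots,s_N(\tau)$ be the image under $A(\tau)^{-1}$ of a fixed $\|\cdot\|_0$-orthonormal basis. This basis is holomorphic in $\tau$, and it is $\|\cdot\|_{\phi_\tau}$-orthonormal when $|\tau|=1$. Define
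$$\Phi_k(x,\tau)=\frac1k\log\sum_j|s_j(\tau)(x)|^2,\qquad T_k=\omega+dd^c\Phi_k.$$
The function $\Phi_k$ is smooth on $X\times\overline\D$, and each $\Phi_{k,\tau}$ is a K\"ahler potential. The form $kT_k$ is the pullback of the Fubini-Study form by $[s_1:\dots:s_N]$, so $T_k\ge0$.

\begin{proposition}\label{prop:energy}
The functions $\Phi_k$ have the following properties.
\begin{enumerate}
\item For $|\tau|=1$ we have $\Phi_{k,\tau}=\phi_\tau+O(k^{-2})$ in $C^2(X)$.
\item On $X\times\overline\D$ we have $\Phi_k\le\Phi+O(k^{-2})$ and $|\Phi_k|\le I+o(1)$.
\item For all $\tau\in\overline\D$ we have
$$-CI-o(1)\le k\big(E(\Phi_{k,\tau})-E(\Phi_\tau)\big)\le o(1).$$
\end{enumerate}
\end{proposition}

\begin{proof}
On the boundary $\Phi_{k,\tau}=\phi_\tau+k^{-1}\log\rho_{\phi_\tau}$, so (1) follows from \eqref{eq:TYZ}. The comparison principle then gives the first half of (2). With \eqref{eq:cocycle} this gives the upper bound in (3).

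Let $e^{\lambda_j/2}$ be the singular values of $A(\tau)^{-1}$. From the definition of the norms,
\begin{equation}\label{eq:lambda}
\max_j|\lambda_j|\le kI+O(1)
\end{equation}
for $|\tau|=1$. The maximum principle for $\|A\|$ and $\|A^{-1}\|$ extends this to $\overline\D$. Now fix $\tau$. By the singular value decomposition there is a $\|\cdot\|_0$-orthonormal basis $(e_j)$ such that the path
$$u_t=\frac1k\log\sum_je^{t\lambda_j}|e_j|^2$$
joins $u_0=k^{-1}\log\rho_0$ to $u_1=\Phi_{k,\tau}$. Together with \eqref{eq:lambda}, this proves the second half of (2).

The function $u_{\operatorname{Re}t}(x)$ is $\omega$-psh on $X\times\C$, so $E(u_t)$ is convex by \eqref{eq:push}. Therefore
$$E(\Phi_{k,\tau})\ge E(u_0)+\frac{n+1}k\sum_j\lambda_j\int_X\frac{|e_j|^2}{\rho_0}\,\omega_{u_0}^n.$$
By \eqref{eq:TYZ} we have $E(u_0)=O(k^{-2})$ and $|\omega_{u_0}^n/(\rho_0\omega^n)-1|\le C/k$. Also $\int_X|e_j|^2\omega^n=V/N$. Using \eqref{eq:lambda} we obtain
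\begin{equation}\label{eq:chow}
E(\Phi_{k,\tau})\ge\ell(\tau)-\frac{CI}k-O(k^{-2}),\qquad\ell(\tau):=\frac{(n+1)V}{kN}\sum_j\lambda_j.
\end{equation}
Since $\sum_j\lambda_j=-\log|\det A(\tau)|^2$, the function $\ell$ is harmonic. Its boundary values are $\mathcal L(\phi_\tau)$, where
$$\mathcal L(u):=-\frac{(n+1)V}{kN}\log\det G_u.$$

It remains to compare $\mathcal L$ with $E$ on the boundary. For $u=\phi_\tau$ and $0\le t\le1$, differentiating the norm and using \eqref{eq:TYZ} gives
\begin{align*}
\frac d{dt}\mathcal L(tu)&=(n+1)\int_X\Big(u-\frac1k\tr_{\omega_{tu}}dd^cu\Big)\rho_{tu}\,\omega_{tu}^n\\
&=\frac d{dt}E(tu)-\frac{n+1}{2k}\frac d{dt}\mathcal M(tu)+O(k^{-2}).
\end{align*}
Here we used that $\tr_{\omega_{tu}}dd^cu$ has integral zero against $\omega_{tu}^n$. All three functionals vanish at $0$, so for $|\tau|=1$
$$k\big(E(\Phi_\tau)-\ell(\tau)\big)=\frac{n+1}2\mathcal M(\phi_\tau)+o(1)\le CI+o(1).$$
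The left side is harmonic in $\tau$, so the upper bound holds on all of $\overline\D$. Combined with \eqref{eq:chow}, this is the lower bound in (3).
\end{proof}

\begin{corollary}\label{cor:convergence}
For each $\tau\in\D$ the measures $\omega_{\Phi_{k,\tau}}^n$ converge weakly to $\omega_{\Phi_\tau}^n$. For each $\chi\in C_c^\infty(\D)$ we have $\int\chi\,T\wedge T_k^n\to0$.
\end{corollary}

\begin{proof}
Choose constants $\delta_k=O(k^{-2})$ such that $w_k:=\Phi-\Phi_k+\delta_k\ge0$. We first work on one fibre and omit $\tau$. By \eqref{eq:cocycle} and Proposition \ref{prop:energy}(3),
\begin{equation}\label{eq:w}
0\le\int_Xw_k\,\omega_\Phi^j\wedge\omega_{\Phi_k}^{n-j}=O(1/k)\qquad(0\le j\le n).
\end{equation}
Put $\Theta=\sum_{j=0}^{n-1}\omega_\Phi^j\wedge\omega_{\Phi_k}^{n-1-j}$, so that $\omega_\Phi^n-\omega_{\Phi_k}^n=dd^cw_k\wedge\Theta$. Then
\begin{equation}\label{eq:dw}
\int_Xdw_k\wedge d^cw_k\wedge\Theta=\int_Xw_k(\omega_{\Phi_k}^n-\omega_\Phi^n)=O(1/k).
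\end{equation}
For $f\in C^\infty(X)$, the Cauchy-Schwarz inequality now gives
$$\int_Xf(\omega_\Phi^n-\omega_{\Phi_k}^n)=-\int_Xdf\wedge d^cw_k\wedge\Theta=O(k^{-1/2}).$$

For the second claim, write $T=T_k+dd^cw_k$. By \eqref{eq:push} and the harmonicity of $E(\Phi_\tau)$,
$$\int\chi\,T\wedge T_k^n=\int_\D\Big(E(\Phi_{k,\tau})-E(\Phi_\tau)+\int_Xw_k\,\omega_{\Phi_{k,\tau}}^n\Big)dd^c\chi=O(1/k).\qedhere$$
\end{proof}

\subsection{Counting Branch Points}

Let $a=(a_{pj})$ be an $n\times N$ matrix of independent standard complex Gaussians. Consider the holomorphic section
$$f_a=\Big(\sum_ja_{1j}s_j,\ \dots,\ \sum_ja_{nj}s_j\Big)$$
of $(L^k)^{\oplus n}$ over $X\times\D$, and its zero set $Z_a$. This is the preimage under $[s_1:\dots:s_N]$ of a uniformly distributed linear subspace of codimension $n$. So Crofton's formula (see \cite{SZ}) gives
\begin{equation}\label{eq:crofton}
\EE[Z_a]=k^nT_k^n.
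\end{equation}
Along $Z_a$, the derivative $d_Xf_a$ in the $X$ directions is intrinsically defined. Its determinant $J_a$ is a holomorphic section of $K_X\otimes L^{nk}$ over $Z_a$.

\begin{lemma}\label{lem:curve}
For almost every $a$, the set $Z_a$ is a smooth curve and its projection to $\D$ is a branched covering of degree $k^nV$. The ramification divisor $\Ram_a$ of this covering is the zero divisor of $J_a$.
\end{lemma}

\begin{proof}
The $s_j$ have no common zero, so by Sard's theorem $f_a$ is almost surely transverse to the zero section. Then $Z_a$ is a smooth curve with conormal bundle $(L^{-k})^{\oplus n}$. If a component of $Z_a$ lay in a fibre, it would be compact, and $d\tau$ would be a nonzero holomorphic section of its conormal bundle. This is impossible because $L$ is ample.

The projection is thus proper and nonconstant on each component, and its degree is the intersection number $k^nV$. Locally, the signed maximal minors of the $n\times(n+1)$ matrix $df_a$ form a nonvanishing tangent vector field on $Z_a$. Its $\tau$-component is $\pm J_a$, which proves the last claim.
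\end{proof}

\begin{lemma}\label{lem:rice}
Fix $\tau\in\D$ and let $Z_{a,\tau}\subset X$ be the fibre of $Z_a$. Put
$$q=k^ne^{nk\Phi_{k,\tau}}\,\omega_{\Phi_{k,\tau}}^n/\omega^n,$$
and let $\Gamma$ be an $n\times n$ matrix of independent standard complex Gaussians. Then for every Borel function $H\ge0$,
$$\EE\sum_{x\in Z_{a,\tau}}H\big(x,|J_a(x)|^2\big)=\frac{k^n}{n!}\int_X\EE\Big[|\det\Gamma|^2H\big(x,q(x)|\det\Gamma|^2\big)\Big]\omega_{\Phi_{k,\tau}}^n.$$
\end{lemma}

\begin{proof}
We apply the Kac-Rice formula, that is, the coarea formula for the two projections of the manifold $\{(a,x):f_a(x,\tau)=0\}$; see \cite[Chapter 6]{AW}. It expresses the left side as the integral of a density on $X$. In any local coordinates and frame, this density with respect to Lebesgue measure is
$$p_x(0)\,\EE\big[\,|\det d_Xf_a(x)|^2\,H(x,|J_a(x)|^2)\ \big|\ f_a(x)=0\,\big],$$
where $p_x$ is the probability density of $f_a(x)\in\C^n$.

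Fix $x$. A unitary change of the basis $(s_j(\tau))$ alters neither $\Phi_{k,\tau}$ nor the law of $f_a(\cdot,\tau)$. As $L^k$ is very ample, we may thus assume that $s_j(x)=0$ for $j>1$, and that $s_j$ vanishes to second order at $x$ for $j>n+1$. Take $s_1$ as a frame and $z_p=s_{p+1}/s_1$, $1\le p\le n$, as coordinates.

Then $f_a(x)$ is the first column of $a$, so $p_x(0)=\pi^{-n}$. The matrix $\Gamma=d_Xf_a(x)$ consists of the next $n$ columns, and is independent of $f_a(x)$. At $x$ we have $|s_1|^2=e^{k\Phi_{k,\tau}}$ and $k\omega_{\Phi_{k,\tau}}=dd^c|z|^2$, whence $|J_a(x)|^2=q(x)|\det\Gamma|^2$. Finally, $\pi^{-n}$ times Lebesgue measure is $(dd^c|z|^2)^n/n!$.
\end{proof}

Define a positive measure $\nu_k$ on $\D$ by
$$\nu_k(D)=k^{-n}\,\EE\deg\big(\Ram_a|_{X\times D}\big).$$
The following bound is the main step towards Theorem \ref{thm:B}.

\begin{proposition}\label{prop:branch}
We have $\nu_k=dd^c\mathcal M_k$, where
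$$\mathcal M_k(\tau)=\Ent(\Phi_{k,\tau})+E_\kappa(\Phi_{k,\tau})+nk\big(E(\Phi_{k,\tau})-E(\Phi_\tau)\big).$$
Consequently, for $\tau_0\in\D$ and $0<r<1$,
$$\nu_k(\D(\tau_0,r))\le\frac{CI+o(1)}{\log(1/r)}.$$
\end{proposition}

\begin{proof}
Let $0\le\chi\in C_c^\infty(\D)$. By Lemma \ref{lem:curve} and the Poincar\'e-Lelong formula on $Z_a$,
\begin{equation}\label{eq:PL}
\langle\Ram_a,\chi\rangle=\int_\D\Big(\sum_{x\in Z_{a,\tau}}\log|J_a|^2\Big)dd^c\chi+\int_{Z_a}\chi\,(nk\omega+\kappa).
\end{equation}
Lemma \ref{lem:rice} shows that, for fixed $k$, the expectation of $\sum_x|\log|J_a|^2|$ is bounded in $\tau$. So Fubini's theorem applies to the first term. Since $\EE|\det\Gamma|^2=n!$, the same lemma gives
$$k^{-n}\,\EE\sum_{x\in Z_{a,\tau}}\log|J_a|^2=\Ent(\Phi_{k,\tau})+nk\int_X\Phi_{k,\tau}\,\omega_{\Phi_{k,\tau}}^n+c_k,$$
with $c_k$ independent of $\tau$. Taking expectations in \eqref{eq:PL} and using \eqref{eq:crofton}, we get
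\begin{align*}
\int\chi\,d\nu_k&=\int_\D\Ent(\Phi_{k,\tau})\,dd^c\chi+nk\int(\Phi_k\,dd^c\chi+\chi\,\omega)\wedge T_k^n+\int\chi\,\kappa\wedge T_k^n\\
&=\int_\D\Ent(\Phi_{k,\tau})\,dd^c\chi+nk\int\chi\,T_k^{n+1}+\int\chi\,\kappa\wedge T_k^n.
\end{align*}
By \eqref{eq:push} and the harmonicity of $E(\Phi_\tau)$, this equals $\int_\D\mathcal M_k\,dd^c\chi$.

The function $\mathcal M_k$ is continuous on $\overline\D$. Proposition \ref{prop:energy} gives $\mathcal M_k\le CI+o(1)$ on $\partial\D$. Because the entropy is nonnegative, it also gives $\mathcal M_k(\tau_0)\ge-CI-o(1)$. The Poisson-Jensen formula now yields
$$\int_\D\log\Big|\frac{1-\bar\tau_0\tau}{\tau-\tau_0}\Big|^2d\nu_k(\tau)\le\max_{\partial\D}\mathcal M_k-\mathcal M_k(\tau_0)\le CI+o(1).$$
The integrand is positive, and is at least $2\log(1/r)$ on $\D(\tau_0,r)$.
\end{proof}

\section{Restatement of Main Theorems}

We prove both theorems in a more precise form. In the first, $(X,\omega)$ is again an arbitrary compact K\"ahler manifold.

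\begin{theorem}\label{thm:dense}
Let $\phi\in\mathcal B$ and $\tau_*\in\partial\D$, and let $D\subset\D$ be a domain containing all points of $\D$ near $\tau_*$. There is a constant $C$ such that for all small $\epsilon>0$ there is a smooth function $\psi$ on $X\times\partial\D$ with the following properties.
\begin{enumerate}
\item $\psi$ is supported in $X\times\{|\tau-\tau_*|\le C\epsilon\}$.
\item $|\psi|\le C\epsilon^2$ and $\|\psi\|_{C^2(X\times\partial\D)}\le C$.
\item $\phi+\psi\in\mathcal B$, and its solution has no harmonic graph over $D$.
\end{enumerate}
\end{theorem}

Items (1) and (2) give $\|\psi\|_{W^{2,p}}=O(\epsilon^{1/p})$. So Theorem \ref{thm:A} follows from Theorem \ref{thm:dense}, Corollary \ref{cor:open} and the Sobolev embedding.

For the second, let $\ev_\tau(g)=g(\tau)$.

\begin{theorem}\label{thm:measure}
Suppose that $[\omega]$ is a real multiple of an integral class. There is a constant $C=C(X,\omega)$ such that for each $\phi\in\mathcal B$ and each $D=\D(\tau_0,r)$ with $0<r<1$, there is a positive Borel measure $\mu$ on $\mathcal H_\Phi(D)$ satisfying
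$$\mu(\mathcal H_\Phi(D))\ge V-\frac{C\,I(\phi)}{\log(1/r)},\qquad(\ev_\tau)_*\mu\le\omega_{\Phi_\tau}^n\quad\text{for all }\tau\in D.$$
\end{theorem}

The set $K$ of Theorem \ref{thm:B} is $\ev_{\tau_0}(\mathcal H_\Phi(D))$. It is compact by Corollary \ref{cor:open}, and its $\omega_{\Phi_{\tau_0}}^n$-measure is at least the mass of $\mu$. Since $\omega_{\Phi_{\tau_0}}^n$ has total mass $V$, Theorem \ref{thm:B} follows.

\section{Proof of Theorem \ref{thm:dense}}

Near $\tau_*$ we use the coordinate $s\in\overline\HH$ given by $\tau=\tau_*e^{is}$. Replacing $\omega$ by $\omega_{\phi_{\tau_*}}$ and $\phi$ by $\phi-\phi_{\tau_*}$, we may assume that $\phi$ vanishes at $s=0$. In this section constants $C$ may depend on $\phi$, but not on the parameters $R$ and $\epsilon$ introduced below.

\subsection{The Perturbation}

Choose finitely many coordinate charts, indexed by $1\le j\le m$, and smooth functions $\chi_j\colon X\to[0,1]$ compactly supported in them, such that the interiors of the sets $\{\chi_j=1\}$ cover $X$. Let $f_j$ be the first coordinate of the $j$th chart, and put
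$$c_j=\big(\tr_\omega dd^c|f_j|^2\big)^{-1},\quad\text{so that}\quad c_j\,dd^c|f_j|^2\le\omega.$$
Let $\eta\colon\mathbb R\to[0,1]$ be smooth, supported in $(-\frac12,\frac12)$ and equal to $1$ near $0$. Take $R$ large and $0<\epsilon\le R^{-2}$. With $Q$ as in Proposition \ref{prop:model}, define for real $s$
$$\psi(x,s)=\Big(1-\frac1R\Big)\epsilon^2\sum_{j=1}^m\eta\Big(\frac s\epsilon-j\Big)\chi_j(x)\,c_j(x)\,Q\Big(\frac{f_j(x)}\epsilon,\,R\Big(\frac s\epsilon-j\Big)\Big).$$
Each chart is given its own arc, so for each $s$ at most one term is nonzero.

The function $\psi$ is supported in $\{0<s<(m+1)\epsilon\}$, and satisfies $|\psi|\le C\epsilon^2$ and $\|\psi\|_{C^2}\le CR^2$. Plurisubharmonicity of $U_b$ gives $Q_{\xi\bar\xi}\ge-1$, and hence
$$dd^c\psi(\cdot,s)\ge-(1-R^{-1}+C\epsilon)\,\omega.$$
Also $dd^c\phi(\cdot,s)\ge-C\epsilon\,\omega$ for $|s|\le(m+1)\epsilon$. As $\epsilon\le R^{-2}$, it follows that $\phi+\psi\in\mathcal B$ when $R$ is large. By \eqref{eq:stability}, its solution $\Phi'$ satisfies
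\begin{equation}\label{eq:close}
|\Phi'-\Phi|\le C\epsilon^2.
\end{equation}

It therefore suffices to find one large $R$ such that $\mathcal H_{\Phi'}(D)$ is empty for every $\epsilon\le R^{-2}$.

\subsection{A Gradient Estimate}

\begin{lemma}\label{lem:gradient}
If $R$ is large, then every $g\in\mathcal H_{\Phi'}(D)$ satisfies
$$|g'(s)|\le\frac{C\epsilon}{\operatorname{Im}s}\qquad\text{for }s\in\HH,\ |s|\le(m+1)\epsilon.$$
\end{lemma}

\begin{proof}
Fix such a point $s_1$, and let $B=B(s_1,\frac12\operatorname{Im}s_1)$. For large $R$ the closure of $B$ lies in $D$. We must show that
$$\Lambda:=\max_{s\in\overline B}\ \dist(s,\partial B)\,|g'(s)|\le C\epsilon.$$
Assume $\Lambda>0$, let the maximum be attained at $s_0$, and put $d=\dist(s_0,\partial B)$. On $B(s_0,d/2)$ we have $|g'|\le2\Lambda/d$. Since $X$ has finite diameter, it follows that $\dist(g(s),g(s_0))\le C\min(\Lambda,1)$ there.

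The unperturbed solution $\Phi$ is $C^{1,1}$ up to the boundary and vanishes at $s=0$. So there is a Lipschitz function $\alpha\colon X\to\C$ with
$$|\Phi(x,s)-\operatorname{Re}(\alpha(x)s)|\le C|s|^2.$$
Put $v(s)=\Phi'(g(s),s)-\operatorname{Re}(\alpha(g(s_0))s)$. Then $g^*\omega+dd^cv=0$, and \eqref{eq:close} gives $|v|\le C\epsilon(\min(\Lambda,1)+\epsilon)$ on $B(s_0,d/2)$. By Lemma \ref{lem:area}(2),
$$\int_{B(s_0,d/4)}g^*\omega\le C\epsilon\big(\min(\Lambda,1)+\epsilon\big).$$
This is at most $\hbar$ when $R$ is large. Lemma \ref{lem:area}(1) then gives $\Lambda^2\le C\epsilon(\Lambda+\epsilon)$, and so $\Lambda\le C\epsilon$.
\end{proof}

\subsection{Blowing Up}

Suppose that no $R$ has the required property. Then there are $R_l\to\infty$ and $\epsilon_l\le R_l^{-2}$ for which the perturbed solutions $\Phi'_l$ have harmonic graphs $g_l$ over $D$. We drop the index from $R$ and $\epsilon$, and pass to subsequences freely.

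First we choose a chart. The points $\epsilon(j+5i/R)$, $1\le j\le m$, lie on a horizontal segment of length less than $m\epsilon$. On this segment $|g_l'|\le CR$ by Lemma \ref{lem:gradient}. Their images under $g_l$ are therefore within distance $CR\epsilon\le C/R$ of each other, and we may assume that they all converge to one point $x_\infty$. Fix $j$ such that $\chi_j=1$ near $x_\infty$, and put $c=c_j(x_\infty)$.

By the definition of $c_j$, there are holomorphic coordinates $z$ near $x_\infty$ with $z_1=f_j$ and with $\omega=c\,dd^c|z|^2$ at $x_\infty$. Let $z^l$ be the coordinate vector of $g_l(\epsilon(j+5i/R))$. We may assume that $z_1^l/\epsilon$ converges modulo $\mathbb Z[i]$ to some $b\in\C$. Introduce the rescaled variables $(\zeta,\sigma)$ by
$$z=z^l+\epsilon\zeta,\qquad s=\epsilon(j+\sigma/R).$$

Let $P$ be a local potential for $\omega$ near $x_\infty$. On each fixed $\Pi_r$, Taylor's formula shows that $P(z)$ is a pluriharmonic polynomial in $\zeta$ plus $c\epsilon^2|\zeta|^2+o(\epsilon^2)$. Since $\Phi$ is $C^{1,1}$ up to the boundary, we also have on $\Pi_r$
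$$\Phi(z,s)=\phi(z,j\epsilon)+2\operatorname{Re}\Big(\frac{\partial\Phi}{\partial s}(z^l,j\epsilon)\,\frac{\epsilon\sigma}R\Big)+O(\epsilon^2/R).$$
The function $\phi(\cdot,j\epsilon)$ has $C^2$ norm $O(\epsilon)$, so it is affine in $\zeta$ up to an error $O(\epsilon^3)$. Altogether there are pluriharmonic polynomials $h_l(\zeta,\sigma)$, independent of $r$, such that
\begin{equation}\label{eq:taylor}
P+\Phi=h_l+c\epsilon^2\big(|\zeta|^2+o(1)\big)\quad\text{uniformly on each }\Pi_r.
\end{equation}

Now set
$$u_l(\zeta,\sigma)=\frac{P+\Phi'_l-h_l}{c\epsilon^2}.$$
These functions are psh and satisfy $(dd^cu_l)^{n+1}=0$. By \eqref{eq:close} and \eqref{eq:taylor} there is a constant $A$, independent of $r$, such that $|u_l-|\zeta|^2|\le A$ on $\Pi_r$ for large $l$.

For real $\sigma$ we have $\Phi'_l-\Phi=\psi$. On $\Pi_r$, for large $l$, only the $j$th term of $\psi$ is present and both of its cutoffs equal $1$. Hence
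$$u_l=|\zeta|^2+\Big(1-\frac1R\Big)\frac{c_j(z)}c\,Q\Big(\zeta_1+\frac{z_1^l}\epsilon,\sigma\Big)+o(1)\longrightarrow U_b$$
locally uniformly on $\C^n\times\mathbb R$. By Lemma \ref{lem:blowup}, $u_l\to U_b$ locally uniformly on $\C^n\times\HH$.

Finally we rescale the graphs, putting
$$\gamma_l(\sigma)=\epsilon^{-1}\big(g_l(\epsilon(j+\sigma/R))-z^l\big),\qquad\sigma\in\Delta.$$
We have $\gamma_l(5i)=0$ and $\operatorname{Im}\sigma>1$ on $\Delta$. So Lemma \ref{lem:gradient} shows that for large $l$ the map $\gamma_l$ is well defined, with $|\gamma_l'|\le C$. A subsequence converges locally uniformly to a holomorphic map $\gamma\colon\Delta\to\C^n$. Each $u_l(\gamma_l(\sigma),\sigma)$ is harmonic, because $g_l$ is a harmonic graph. Hence the limit $U_b(\gamma(\sigma),\sigma)$ is harmonic, contrary to Proposition \ref{prop:model}. \qed

\section{Proof of Theorem \ref{thm:measure}}

After multiplying $\omega$ and $\phi$ by a fixed constant, we are in the setting of Section \ref{sec:random}. For $a$ as in Lemma \ref{lem:curve}, let $\mathcal G_a\subset\Hol(D,X)$ be the set of maps whose graph lies in $Z_a$. These graphs are exactly the components of $Z_a\cap(X\times D)$ of degree one over $D$.

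A component of degree $d\ge2$ is a connected open Riemann surface, so it has Euler characteristic at most $1$. By the Riemann-Hurwitz formula it carries at least $d-1\ge d/2$ ramification points, counted with multiplicity. Therefore
\begin{equation}\label{eq:RH}
\#\mathcal G_a\ge k^nV-2\deg\big(\Ram_a|_{X\times D}\big).
\end{equation}

Define a Borel measure on $\Hol(D,X)$ by
$$\mu_k(Y)=k^{-n}\,\EE\,\#(\mathcal G_a\cap Y).$$
The count is measurable in $a$ by the Lusin-Novikov theorem, since the condition $g\in\mathcal G_a$ is closed in $(a,g)$ and $\mathcal G_a$ is almost surely finite. We record three properties of $\mu_k$. First, \eqref{eq:RH} and Proposition \ref{prop:branch} give
\begin{equation}\label{eq:mass}
V\ge\mu_k(\Hol(D,X))\ge V-\frac{CI+o(1)}{\log(1/r)}.
\end{equation}
Second, the graphs in $\mathcal G_a$ are disjoint. So Lemma \ref{lem:rice}, applied to functions of $x$ alone, gives
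\begin{equation}\label{eq:marginal}
(\ev_\tau)_*\mu_k\le\omega_{\Phi_{k,\tau}}^n\quad\text{for all }\tau\in D.
\end{equation}
Third, take $0\le\chi\in C_c^\infty(\D)$ equal to $1$ on $D$. The restriction of $\omega+dd^c\Phi$ to $Z_a$ is a positive measure, so
$$\sum_{g\in\mathcal G_a}\df_\Phi(g)\le\int_{Z_a}(\chi\,\omega+\Phi\,dd^c\chi).$$
By \eqref{eq:crofton} and Corollary \ref{cor:convergence} it follows that
\begin{equation}\label{eq:defect}
\int\df_\Phi\,d\mu_k\le\int\chi\,T\wedge T_k^n\longrightarrow0.
\end{equation}

By Proposition \ref{prop:compact}, the function $\df_\Phi$ is lower semicontinuous and $\mathcal K=\{\df_\Phi\le\hbar/2\}$ is a compact metrizable space. By \eqref{eq:defect}, the $\mu_k$-measure of its complement tends to zero. Let $\mu$ be a weak limit of a subsequence of the measures $\mu_k|_{\mathcal K}$. It has the required mass by \eqref{eq:mass}.

Lower semicontinuity and \eqref{eq:defect} give $\int\df_\Phi\,d\mu=0$, so $\mu$ is carried by $\mathcal H_\Phi(D)$. Each $\ev_\tau$ is continuous, so \eqref{eq:marginal} and Corollary \ref{cor:convergence} give $(\ev_\tau)_*\mu\le\omega_{\Phi_\tau}^n$. \qed

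\section{Partial Smoothness and Laminarity}\label{sec:last}

A solution that is partially smooth in the sense of Chen and Tian, as formulated in \cite[Section 6]{RWN}, has a nonempty open set foliated by harmonic discs. By Theorem \ref{thm:A}, partial smoothness thus fails on every compact K\"ahler manifold, for a $C^0$-open and $W^{2,p}$-dense set of data. Theorem \ref{thm:measure} can be read as a measure-theoretic substitute. As its constant involves only $I(\phi)$, it extends to rougher data, and so to geodesics.

Recall that a closed positive $(1,1)$-current on a surface is \emph{laminar} if, up to arbitrarily small mass, it is locally an integral of pairwise disjoint holomorphic discs \cite{BLS,Dujardin}. We use the following theorem of de Th\'elin \cite{deThelin}. Suppose that $Z_l$ are smooth closed curves in a ball of $\C^2$ whose genus is $O(\operatorname{Area}Z_l)$. Then any limit of $[Z_l]/\operatorname{Area}Z_l$ is laminar.

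\begin{corollary}\label{cor:geodesic}
Suppose that $[\omega]$ is a real multiple of an integral class. Let $\Phi$ be a solution such that $\omega_{\Phi_\tau}\le A\omega$ for some constant $A$ and all $\tau\in\partial\D$.
\begin{enumerate}
\item The conclusions of Theorems \ref{thm:B} and \ref{thm:measure} hold for $\Phi$, with $I(\phi)$ replaced by $\sup|\Phi|+nV\log(A+1)$.
\item If $n=1$, then $\omega+dd^c\Phi$ is laminar near every point of $X\times\D$.
\end{enumerate}
In particular this applies to the weak geodesic joining any two K\"ahler potentials, restricted to any closed disc in the base annulus.
\end{corollary}

\begin{proof}
The boundary values $\phi_\tau$ have uniformly bounded Laplacian, so they are bounded in $C^{1,1/2}(X)$. Mollify them in charts and patch with a partition of unity. The mollifications converge in $C^1$, uniformly in $\tau$, so the patched functions $u$ satisfy $-o(1)\,\omega\le\omega_u\le(A+o(1))\,\omega$. Multiply by a constant slightly less than $1$ and mollify in $\tau$. This gives $\phi^l\in\mathcal B$ converging uniformly to $\phi$, with $\omega_{\phi^l_\tau}\le(A+1)\omega$. Hence
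$$\limsup_lI(\phi^l)\le\sup|\Phi|+nV\log(A+1),$$
and the solutions $\Phi^l$ converge uniformly to $\Phi$ by \eqref{eq:stability}.

For (1), let $\mu^l$ be the measures given by Theorem \ref{thm:measure}. By Proposition \ref{prop:compact} they are carried by one compact set, and any weak limit is carried by $\mathcal H_\Phi(D)$. Both inequalities pass to the limit, since the Monge-Amp\`ere operator is continuous under uniform convergence \cite{BT}.

For (2), rescale $\omega$ as before and fix $D=\D(0,r)$ with $r<1$. Consider first data in $\mathcal B$. When $n=1$, \eqref{eq:w} and \eqref{eq:dw} give on each fibre
$$\int_Xw_k\,\omega=\int_Xw_k\,\omega_\Phi+\int_Xdw_k\wedge d^c\Phi=O(k^{-1/2}).$$
Thus $\Phi_k\to\Phi$ in $L^1(X\times\D)$. At each point, $|f_a|^2e^{-k\Phi_k}$ is the squared modulus of a standard complex Gaussian. It follows that
$$\EE\,\big\|k^{-1}\log|f_a|^2-\Phi\big\|_{L^1}\to0.$$
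Apply this and Proposition \ref{prop:branch} to each $\phi^l$, with $k=k_l$ sufficiently large. By Markov's inequality we can choose smooth curves $Z_l$ that have $O(k_l)$ ramification points over $D$ and satisfy $[Z_l]/k_l\to\omega+dd^c\Phi$. By the Riemann-Hurwitz formula, the total genus of $Z_l$ over $D$ is $O(k_l)$.

Take a coordinate ball, relatively compact in $X\times D$, whose boundary carries no mass of $\omega+dd^c\Phi$. Either the current vanishes on this ball, or the area of $Z_l$ in it is asymptotic to a positive multiple of $k_l$ and de Th\'elin's theorem applies. This proves (2).

The last statement holds because weak geodesics have bounded Laplacian \cite{Chen}.
\end{proof}

\end{document}
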